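# Metastability and the zero-noise limit for attracting heteroclinic networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of a small white-noise perturbation of a flow with an attracting heteroclinic network. On every polynomial time scale the diffusion reduces to an explicit finite Markov chain whose states are heteroclinic cycles. The invariant measure near the network converges to an explicit mixture of point masses, and the mass of every saddle has sharp power asymptotics. Mean exit times are asymptotic to $C\varepsilon^{-\Theta}\log(1/\varepsilon)$. The results hold for planar networks with strictly contracting cycles, and in every dimension under a nondegeneracy condition. No linearization or nonresonance assumption is used.

## 1. Introduction

Consider
$$dX_t=b(X_t)\,dt+\varepsilon\sigma(X_t)\,dW_t,\qquad \varepsilon\to0,$$
where $b$ has an attracting heteroclinic network. The Freidlin–Wentzell quasi-potential [7] vanishes between any two points of the network. It therefore says neither how the process moves within the network nor where on it the invariant measure concentrates.

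**Known results.** After Kifer's work on one saddle [9] and the heuristics of [13, 2], Bakhtin [3] described the process on times of order $\log(1/\varepsilon)$. Almada Monter and Bakhtin [1] removed his linearization assumption in the plane.

The strongest result so far is due to Bakhtin, Chen and Pajor-Gyulai [4]. They consider a fixed finite chain of smoothly linearizable saddles on the boundary of a planar cell. They prove that the probability of escaping the cell at the end of the chain is $h\varepsilon^\theta(1+o(1))$, unless it is superpolynomially small. They present this as a step in a programme to find the limit of the invariant measure. Their description of that limit, and of a hierarchy of polynomial time scales, is explicitly non-rigorous, and they state higher dimensions as an expectation. Abstract metastability theorems for Markov and semi-Markov processes [6, 10] take the transition asymptotics as an input.

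**New results.** In every dimension $d\ge2$ we prove:

- sharp asymptotics for the probability of any finite itinerary (Theorem A);
- the metastable hierarchy on all polynomial time scales (Theorem B);
- existence of the zero-noise limit of the invariant measure, with a formula (Theorem C);
- sharp mean exit times and convergence of the exit law, including the nonconservative case left open in [3, Remark 6.3] (Theorem D).

For chains along a planar cell, Theorem A is essentially due to [4]. To my knowledge, Theorems B–D are new even in the plane.

**Method.** We show that the diffusion is governed by the scalar recursion
$$Z_{n+1}=a_n|Z_n|^{\rho_n}+\varepsilon s_{n+1}G_{n+1},\qquad G_n\text{ independent standard normal}.$$
This is a noisy separatrix map of the kind used heuristically in [13, 2]. We justify it with *relative* error $o(1)$ on events of arbitrarily small polynomial probability. The proof uses one Cameron–Martin shift, in the spirit of the stratification method [5], together with shadowing. We then find times at which the process forgets its past, and sum over all itineraries between them. The last step uses an exponential clock, as in the resolvent approach to metastability [11].

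## 2. Setting and results

The state space is $\mathbb R^d$ or $\mathbb T^d$. The coefficients are smooth, $\sigma(x)$ is invertible, and $X$ does not explode. We write $\varphi^t$ for the flow of $b$, and $L=\log(1/\varepsilon)$. The variable $G$ is standard normal and $\mathsf n_s$ is the density of $sG$. The letters $C,\delta$ denote positive constants that may change.

### 2.1. Hypotheses

**(H1)** The network $\Gamma$ consists of finitely many hyperbolic equilibria $z$, called *saddles*, and their unstable manifolds. Each $z$ has exactly one unstable eigenvalue $\lambda_z$, with unit eigenvector $v_z$. Both unstable branches, called *edges*, converge to saddles of $\Gamma$. The resulting directed graph is strongly connected.

An attractor contains its unstable manifolds. So these must be one-dimensional in any attracting network made of finitely many orbits.

Let $e$ be an edge with head $z$. Parametrize it as an orbit $\gamma_e(t)$, with $p_e=\gamma_e(0)$ close to $z$. Let $e^\pm$ be the edges leaving $z$ along $\pm v_z$, and let $\Phi(t,s)$ be the propagator of $\dot\xi=Db(\gamma_e(t))\xi$. Since $\gamma_e(t)\to z$ exponentially, Duhamel's formula and Gronwall's inequality give
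$$\|\Phi(t,s)\|\le Ce^{\lambda_z(t-s)}\quad(t\ge s\ge0),\qquad \lim_{t\to\infty}e^{-\lambda_zt}\Phi(t,s)=v_z\psi_e(s)^\top. \tag{1}$$
Here $\psi_e$ solves the adjoint equation. As $t\to\infty$, the vector $e^{\lambda_zt}\psi_e(t)$ converges and $e^{\lambda_zt}\psi_e(t)\cdot v_z\to1$.

The vector $\psi_e$ is normal to the stable manifold of $z$, and hence to $e$. Near the tail of $e$ the flow contracts transversally to $e$. Thus $|\psi_e(t)|\le Ce^{-\delta|t|}$ on $\mathbb R$, and we may set
$$s_e^2=\int_{-\infty}^\infty|\sigma(\gamma_e(t))^\top\psi_e(t)|^2\,dt. \tag{2}$$
Near $p_e$, let $D_e$ be the multiple of the signed distance to $W^s_{\rm loc}(z)$ that satisfies $\nabla D_e(p_e)=\psi_e(0)$.

A *corner* is a pair $c=(e,e^\pm)$. Its sign is $\operatorname{sg}c=\pm$.

**(H2)** For each corner $c=(e,e')$ there are $a_c\ne0$ and $\rho_c>0$ with the following property. If an orbit starts at $x$, passes the saddle once, and follows $e'$ to $x'$, then
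$$D_{e'}(x')\sim a_c|D_e(x)|^{\rho_c}\qquad\text{as }x\to p_e,\ x'\to p_{e'}.$$

**Lemma 1.** *Condition (H2) holds for a corner $(e,e')$ at $z$ in each of the following cases.*

(a) *The dimension is $d=2$. Then $\rho_c=\lambda^s/\lambda_z$, where $-\lambda^s$ is the stable eigenvalue.*

(b) *There is a simple real eigenvalue $-\lambda^s<0$, all other stable eigenvalues have smaller real part, and the limits*
$$\mathbf a=\lim_{t\to\infty}e^{\lambda^st}(\gamma_e(t)-z),\qquad \mathbf b=\lim_{t\to\infty}e^{\lambda^st}\psi_{e'}(-t)$$
*are nonzero. Then $\rho_c=\lambda^s/\lambda_z$.*

(c) *For some $j$ we have $b_j(x)=x_jF(x)$, the hyperplane $\{x_j=0\}$ contains the stable manifold of the head of $e'$, and $x_j\ne0$ on $e$. Then $\rho_c=-F(z)/\lambda_z$.*

The nonvanishing in (b) is the usual generic absence of orbit flips and inclination flips [8]. Case (c) covers cycles of Lotka–Volterra type and the cubic example of [3].

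The flow follows $c=(e,e')$ by the corner $Sc=(e',(e')^{\operatorname{sgn}a_c})$. A *cycle* is a periodic orbit of $S$, and $\mathcal F$ is the set of cycles. In the plane, the cycles are the boundary circuits of the cells.

**(H3)** For every cycle $f$, $\ \prod_{c\in f}\rho_c>1$.

We will see that $\Gamma$ is then an attractor. Fix a compact neighbourhood $U$ of $\Gamma$ inside its basin.

### 2.2. Itineraries

A *path* is a sequence $w=(c_0,\dots,c_{n-1})$ of corners $c_j=(e_j,e_{j+1})$. Write $z_j,\rho_j,a_j$ for the saddle and the constants of $c_j$. The path *switches* at $j\ge1$ if $c_j\ne Sc_{j-1}$.

Starting from $\beta_n=0$, define backwards
$$q_j=\frac{\beta_{j+1}}{\rho_j},\qquad \beta_j=\begin{cases}1&\text{if $w$ switches at }j,\\ \min(1,q_j)&\text{otherwise.}\end{cases}$$
The *cost* of $w$ is
$$\theta(w)=\sum_j(q_j-1)^+.$$
Starting from $\alpha_0=1$, define forwards
$$\zeta_j=\max(\alpha_j,q_j),\qquad \alpha_{j+1}=\min(1,\rho_j\zeta_j),\qquad A_j(y)=a_j|y|^{\rho_j}\mathbf 1_{\{\rho_j\zeta_j\le1\}}.$$
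Finally set $h(w)=H_0(0)$, where $H_n=1$ and
$$H_j(v)=\begin{cases}H_{j+1}(A_j(v)),&\alpha_j<1,\\[3pt] \displaystyle\int_{y\operatorname{sg}c_j>0}\mathsf n_{s_{e_j}}\big(y\mathbf 1_{\{\zeta_j=1\}}-v\big)H_{j+1}(A_j(y))\,dy,&\alpha_j=1.\end{cases}$$

Fix small disjoint balls $B_e$ around the points $p_e$, and then sufficiently small balls $B_z\subset U$ around the saddles. The *itinerary* of $X$ lists the balls $B_e$ that it visits, a new entry being made only after a visit to some $B_z$.

Fix a starting point $x_0=\gamma_{e_0}(t^\circ)$. By moving $p_{e_0}$ we may assume $t^\circ<0$. Let $h^\circ(w)$ be $h(w)$ computed with the integral (2) restricted to $[t^\circ,\infty)$ at step $j=0$.

**Theorem A.** *Assume (H1) and (H2). For every path $w$ starting with $e_0$, we have $0<h^\circ(w)<\infty$ and*
$$\mathbb P_{x_0}(\text{the itinerary begins with }w)\sim h^\circ(w)\,\varepsilon^{\theta(w)}.$$
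*Conditionally on this event, the duration of the passage at $z_j$, divided by $L$, tends to $\zeta_j/\lambda_{z_j}$ in probability.*

For example, if $w=(c_0,c_1)$ switches at $1$ and $\rho_0<1$, then
$$\theta(w)=\frac1{\rho_0}-1,\qquad h(w)=\frac{(s_{e_1}/|a_0|)^{1/\rho_0}\,\mathbb E\,(G^+)^{1/\rho_0}}{\sqrt{2\pi}\,s_{e_0}}.$$

### 2.3. The chain on cycles

From now on assume (H1)–(H3). Write each cycle as a closed path $f=(c_0,\dots,c_{k-1})$ such that
$$\rho_j\rho_{j+1}\cdots\rho_{k-1}>1\qquad\text{for all }j. \tag{3}$$
To achieve this, extend $\log\rho_j$ periodically and cut at a strict record of its partial sums after the first period. Let $e_f$ be the first and last edge of $f$.

Fix a sufficiently large integer $N$, specified in Lemma 5. The $N$-fold repetitions $f^N$ are called *blocks*. An *excursion from $f$* is a path that starts with $e_f$ and stops on first completing a block. It is an excursion *to $g$* if that block is $g^N$.

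Let $\theta_{fg}$ be the least cost of an excursion from $f$ to $g$. Let $h_{fg}$ be the sum of $h(w)$ over the minimizers. Let $\theta_f(z)$ be the least cost of an excursion from $f$ that passes $z$, and put
$$\ell_f(z)=\sum_{\text{minimizers }w}h(w)\sum_{j:\,z_j=z}\frac{\zeta_j}{\lambda_z}.$$
Empty sets have cost $\infty$ and contribute zero. We will prove that the minima are attained and the series converge. Set
$$\ell_f=\sum_{z:\,\theta_f(z)=0}\ell_f(z),\qquad \nu_f=\frac1{\ell_f}\sum_{z:\,\theta_f(z)=0}\ell_f(z)\,\delta_z.$$

A *forest* is a set of arrows between cycles, with at most one arrow out of each cycle and no closed loop. Its *roots* are the cycles without an outgoing arrow. Given $\chi,t>0$, give a forest the weight
$$\prod_{f\to g}h_{fg}\varepsilon^{\theta_{fg}}\prod_{\text{roots }f}\frac{\ell_f\,\varepsilon^\chi}{t}.$$
Let $\Pi_\varepsilon(f,g)$ be the fraction of the total weight carried by forests in which $g$ is the root of the tree containing $f$. This is a bounded ratio of finite sums of positive monomials, so $\Pi=\lim_{\varepsilon\to0}\Pi_\varepsilon$ exists.

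**Theorem B (metastability).** *Let $\mathbf e_1<\mathbf e_2<\cdots$ be a Poisson process, independent of $X$, with mean spacing $t\,\varepsilon^{-\chi}L$. There is a probability vector $\pi$ on $\mathcal F$, independent of $\chi$ and $t$, such that for all bounded continuous $\Psi_1,\dots,\Psi_k$,*
$$\lim_{\varepsilon\to0}\mathbb E_{x_0}\prod_{i=1}^k\Psi_i(X_{\mathbf e_i})=\sum_{f_0,\dots,f_k}\pi(f_0)\prod_{i=1}^k\Pi(f_{i-1},f_i)\,\nu_{f_i}(\Psi_i).$$
*Let $V_n$ be the least total cost of a forest with $n$ roots. The function $\chi\mapsto\min_n(V_n+n\chi)$ has fewer than $|\mathcal F|$ breakpoints. On each of the open intervals they determine, $\Pi$ depends on neither $\chi$ nor $t$.*

Let $\mathsf T_f(\varepsilon)$ be the sum of $\prod_{g\to g'}h_{gg'}\varepsilon^{\theta_{gg'}}$ over the forests whose only root is $f$.

**Theorem C (zero-noise limit).** *Let $\mu_\varepsilon$ be an invariant probability measure of $X$. For every saddle $z$,*
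$$\frac{\mu_\varepsilon(B_z)}{\mu_\varepsilon(U)}\sim\frac{\sum_f\mathsf T_f(\varepsilon)\,\ell_f(z)\,\varepsilon^{\theta_f(z)}}{\sum_f\mathsf T_f(\varepsilon)\,\ell_f}\sim C_z\,\varepsilon^{\Theta_z}, \tag{4}$$
*with $C_z>0$ and $\Theta_z\ge0$. Moreover, $\mu_\varepsilon(\,\cdot\mid U)$ converges weakly to*
$$\mu_0=\sum_{z:\,\Theta_z=0}C_z\,\delta_z.$$
*Suppose the flow is cellular on $\mathbb T^2$, meaning that all points except finitely many hyperbolic sources are attracted to $\Gamma$. Then $\mu_\varepsilon$ itself converges to $\mu_0$.*

**Theorem D (exit problem).** *Let $\Omega$ be a smooth domain with $\overline\Omega\subset U$ and $e_0\subset\Omega$. Suppose that $\partial\Omega$ meets $\Gamma$, contains no saddle, and is transversal to the edges. Let $\tau_\Omega$ be the exit time. Then the law of $X_{\tau_\Omega}$ under $\mathbb P_{x_0}$ converges, and for some $C>0$ and $\Theta\ge0$,*
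$$\mathbb E_{x_0}\tau_\Omega\sim C\,\varepsilon^{-\Theta}\log(1/\varepsilon).$$

All the exponents, and hence the support of $\mu_0$, are independent of $\sigma$. The weights of $\mu_0$ depend on $\sigma$ only through the numbers $s_e$.

**Example.** Suppose both edges leaving $z_i$ go to $z_{i+1}$, with indices modulo $k$, and all corners at $z_i$ have the same exponent $\rho_i$. The four-cell checkerboard flow on $\mathbb T^2$ is of this form. Index the saddles so that (3) holds. Every excursion consists of whole turns, and a path of cost zero has $\zeta_j=\alpha_j$. Therefore
$$\mu_0\ \propto\ \sum_{i=0}^{k-1}\frac{\alpha_i}{\lambda_{z_i}}\,\delta_{z_i},\qquad \alpha_0=1,\quad\alpha_{i+1}=\min(1,\rho_i\alpha_i).$$

**Scope.** Theorem B observes the process at Poisson times; convergence at deterministic times is not claimed. We do not treat effective diffusivity, the other aim named in [4]. In dimension $d\ge3$, (H2) generally fails when the leading stable eigenvalues are complex.

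## 3. Preliminaries

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(\varepsilon^\infty)$, that is, $O(\varepsilon^p)$ for every $p$. All such bounds, and all $o(1)$ terms, are uniform in the starting point.

Fix any $K$. Gronwall's inequality and the exponential martingale inequality show that w.o.p.
$$\sup_{0\le t\le1}|X_{n+t}-\varphi^tX_n|\le\varepsilon L \tag{5}$$
for all integers $n\le\varepsilon^{-K}$ at which $X_n$ lies in a fixed compact set.

Near a saddle $z$, take smooth coordinates $x=(u,y)\in\mathbb R\times\mathbb R^{d-1}$ in which the local stable and unstable manifolds are $\{u=0\}$ and $\{y=0\}$. Let $u$ increase along $v_z$. With $\lambda=\lambda_z$,
$$\dot u=(\lambda+O(|x|))u,\qquad \dot y=\mathsf B(x)y,$$
where $\mathsf B(0)$ is stable. Let $O_z=\{|u|<r_0,\ |y|<r_0\}$, with an adapted norm for $y$ and with $r_0$ small. These sets are disjoint and meet $\Gamma$ only in the local invariant manifolds. We take $p_e\in O_z$ when $z$ is the head of $e$.

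We use the Lipschitz shadowing lemma [12, §1.2]: for small $r_0$ and $\Delta$, every finite $\Delta$-pseudo-orbit of $\varphi^1$ in $O_z$ lies within $C\Delta$ of a true orbit.

An orbit that stays in $O_z$ during $[0,t_*]$ satisfies
$$|y(t)|\le Ce^{-\delta t},\qquad |u(t)|\le Ce^{-\delta(t_*-t)}. \tag{6}$$
Suppose it starts at $x\to p_e$, with $D_e(x)\neq0$ of fixed sign, and let $t_*$ be its exit time. It exits along $e^{\operatorname{sgn}D_e(x)}$. By (6) and dominated convergence, the integral over $[0,t_*]$ of any smooth function vanishing at $z$ has a finite limit. Applying this to $\dot u/u-\lambda$ gives
$$|u(t)|\asymp e^{\lambda t}|D_e(x)|,\qquad e^{\lambda t_*}|D_e(x)|\to\text{const}>0. \tag{7}$$

**Proof of Lemma 1.** (c) Apply the same observation to $F-F(z)$. It gives $x_j(t_*)\sim\text{const}\cdot e^{F(z)t_*}$ with a nonzero constant. Also $D_{e'}(x')$ is asymptotically a nonzero multiple of $x_j(t_*)$. Now use (7).

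(b) As $t\to\infty$, the matrix $e^{t(\mathsf B(0)+\lambda^s)}$ converges to a rank-one spectral projection. Duhamel's formula then shows that $\mathbf a$ and $\mathbf b$ exist and are multiples of the right and left eigenvectors. Hence $\mathbf a\cdot\mathbf b\ne0$.

By (6), the integral of $\|\mathsf B(x(t))-\mathsf B(0)\|$ is bounded on $[0,t_*]$ and is $O(e^{-\delta R})$ on $[R,t_*-R]$. So $e^{\lambda^st}y(t)$ is bounded, and its value at $t_*-R$ tends to $\mathbf a$ if we let $x\to p_e$ and then $R\to\infty$.

Let $\gamma_{e'}(t_1)$ be the point where $e'$ leaves $O_z$. Linearizing about $e'$ during the bounded time that remains after $t_*-R$ gives
$$D_{e'}(x')=\psi_{e'}(t_1-R)\cdot\big(0,y(t_*-R)\big)+o(e^{-\lambda^st_*}).$$
Thus $e^{\lambda^st_*}D_{e'}(x')\to e^{\lambda^st_1}\,\mathbf a\cdot\mathbf b$, and (7) finishes the proof.

(a) Here $y$ along $e$ and $\psi_{e'}$ along $e'$ solve scalar linear equations with exponentially convergent coefficients. So $\mathbf a,\mathbf b\ne0$ and (b) applies. ∎

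**Lemma 2.** *The network is an attractor. There are $\kappa\in(0,\frac12]$ and a continuous function $V\ge\operatorname{dist}(\cdot,\Gamma)$ on its basin, vanishing on $\Gamma$, with the following property. For every $K$, if $X_0\in U$, then w.o.p.*
$$V(X_t)\le e^{-\delta t}V(X_0)+C\varepsilon^{2\kappa}\qquad\text{for all }t\le\varepsilon^{-K}.$$

**Proof.** Take an orbit starting close to $\Gamma$. Let $t_0<t_1<\cdots$ be the times at which it crosses small transversals at the points $p_e$, and put $t_{-1}=0$. If the orbit converges to a saddle, the last interval is infinite. By (6),
$$\operatorname{dist}(\varphi^{t_n+t}x,\Gamma)\le Ce^{-\delta t}\qquad(0\le t\le t_{n+1}-t_n).$$

Let $\Lambda_n$ be the value of $\log(1/|D_e|)$ at time $t_n$. Then $\Lambda_0$ is large and $t_0\le C\Lambda_0$. The corners follow $S$, and by (H2) and (7),
$$\Lambda_{n+1}=\rho_{c_n}\Lambda_n+O(1),\qquad t_{n+1}-t_n\asymp\Lambda_n.$$
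By (H3), $\Lambda_j\le Ce^{-\delta(n-j)}\Lambda_n$ for $j\le n$. Therefore $t_n\le C(t_n-t_{n-1})$, and the distance to $\Gamma$ at time $t_n$ is at most $Ce^{-\delta t_n}$. By Gronwall's inequality, the distance at time $t_n+t\le t_{n+1}$ is at most $C\min(e^{-\delta t_n+Ct},e^{-\delta t})$. With a new $\delta$, we conclude that
$$\operatorname{dist}(\varphi^tx,\Gamma)\le Ce^{-2\delta t}.$$
This holds near $\Gamma$, and therefore uniformly on compact subsets of the basin.

Put $V(x)=\sup_{t\ge0}e^{\delta t}\operatorname{dist}(\varphi^tx,\Gamma)$. Then $V\circ\varphi^t\le e^{-\delta t}V$. Also $V$ is locally Hölder, because
$$|V(x)-V(x')|\le C\sup_te^{\delta t}\min\big(e^{Ct}|x-x'|,\,e^{-2\delta t}\big).$$
Take $2\kappa$ below the Hölder exponent and iterate (5). ∎

## 4. The stochastic separatrix map

Put $T=\sqrt L$. Near the tail of each edge define the *gate*
$$\Sigma_e=\{x:\ |x-\gamma_e(-T)|\le\varepsilon^\kappa,\ V(x)\le\varepsilon^\kappa\},\qquad\Sigma=\bigcup_e\Sigma_e.$$
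Let $\tau=\inf\{t\ge T:X_t\in\Sigma\}$.

**Proposition 3.** *There are functions $m_e:\Sigma_e\to[-\varepsilon^\kappa,\varepsilon^\kappa]$ with the following property. If $X_0=x\in\Sigma_e$ and $z$ is the head of $e$, there is a random variable $Z$ satisfying (a) and (b).*

(a) *Uniformly over all intervals $I\subset\mathbb R$,*
$$\mathbb P_x(Z\in I)=(1+o(1))\,\mathbb P\big(m_e(x)+\varepsilon s_eG\in I\big)+O(\varepsilon^\infty).$$

(b) *Put $e'=e^{\operatorname{sgn}Z}$ and $c=(e,e')$. Then w.o.p. $X_\tau\in\Sigma_{e'}$ and*
$$m_{e'}(X_\tau)=(1+o(1))\,a_c|Z|^{\rho_c}+O(\varepsilon/L^2), \tag{8}$$
$$\tau=\lambda_z^{-1}\log(1/|Z|)+O(1)\le L^2,\qquad \sup_{t\le\tau}|X_t-\gamma_e(t-T)|=o(1). \tag{9}$$

**Proof.** Drop the indices $e,z$, and shift time so that the process starts at time $-T$. The letter $\tau$ still denotes the duration of the step. Put $r=\varepsilon^{\kappa/2}$. Write $\lesssim$ for an inequality up to a factor $\varepsilon^{-o(1)}$, which absorbs $e^{CT}$ and powers of $L$.

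*Step 1: a truncated equation.* Let $\bar\xi$ be the nearest point to $\xi$ in the closed ball of radius $r$ about $0$. Put
$$Q(t,\xi)=b(\gamma(t)+\bar\xi)-b(\gamma(t))-Db(\gamma(t))\bar\xi.$$
Then $|Q|\le Cr^2$, and $Q$ is $Cr$-Lipschitz in $\xi$. On $[-T,L^2]$ set
$$\hat s^2=\int_{-T}^{L^2}|\sigma(\gamma)^\top\psi|^2dt,\qquad k=\frac{\sigma(\gamma)^\top\psi}{\hat s},\qquad G=\int_{-T}^{L^2}k\cdot dW.$$
Note that $\hat s=s+O(e^{-\delta T})$. For $\eta\in\mathbb R$, let $\xi^\eta$ solve
$$d\xi=\big[Db(\gamma)\xi+Q(t,\xi)\big]dt+\varepsilon\sigma(\gamma+\bar\xi)(dW+\eta k\,dt),\qquad \xi_{-T}=x-\gamma(-T).$$
Define $Z^\eta=\psi(L^2)\cdot\xi^\eta_{L^2}$ and $Z=Z^0$. Let $m(x)$ be the same quantity for the equation with its last term deleted. It is defined for every $x$ and vanishes at $\gamma(-T)$. Since $\psi$ solves the adjoint equation,
$$d(\psi\cdot\xi)=\psi\cdot Q\,dt+\varepsilon\,\psi\cdot\sigma(\gamma+\bar\xi)(dW+\eta k\,dt). \tag{10}$$

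We claim that for $p\ge2$ and $|\eta|,|\eta'|\le2L$,
$$|m(x)-m(x')-\psi(-T)\cdot(x-x')|\lesssim r|x-x'|, \tag{11}$$
$$\|Z^\eta-m(x)-\varepsilon\hat s(G+\eta)\|_p\lesssim r\varepsilon, \tag{12}$$
$$\|Z^\eta-Z^{\eta'}-\varepsilon\hat s(\eta-\eta')\|_p\lesssim r\varepsilon|\eta-\eta'|. \tag{13}$$
Each estimate compares two solutions $\xi,\xi'$. Let $\Delta$ be $|x-x'|$, $\varepsilon$, or $\varepsilon|\eta-\eta'|$, respectively, and put $M=\sup_te^{-\lambda t}\|\xi_t-\xi'_t\|_p<\infty$.

By (1), $\|\Phi(t,t')\|\lesssim e^{\lambda(t-t')}$ for $-T\le t'\le t$. Duhamel's formula and the Burkholder–Davis–Gundy inequality give $M\lesssim(r+\varepsilon)M+\Delta$. Hence $M\lesssim\Delta$.

Now subtract the two copies of (10), and use $|\psi(t)|\lesssim e^{-\lambda t}$. The differences of $Q$ and of $\sigma$ contribute $\lesssim(r+\varepsilon)M$. Replacing $\sigma(\gamma+\bar\xi)$ by $\sigma(\gamma)$ in the remaining term contributes $\lesssim r\Delta$. This proves (11)–(13).

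In particular, $m$ is $Ce^{-\delta T}$-Lipschitz, and $|m|\le\varepsilon^\kappa$ on the gate.

*Step 2: proof of (a).* Put $Y^\eta=(Z^\eta-m(x))/(\varepsilon\hat s)$. This is the functional $Y^0$ evaluated at $W+\eta\int k$, and the same shift sends $G$ to $G+\eta$. By the Cameron–Martin formula,
$$\mathbb E\big[\mathbf 1_I(Y^\eta)\,\mathsf n_1(G+\eta)\big]=\mathbb E\big[\mathbf 1_I(Y^0)\,\mathsf n_1(G)\,e^{\eta G-\eta^2/2}\big]=\mathbb E\big[\mathbf 1_I(Y^0)\,\mathsf n_1(G-\eta)\big].$$
Integrate over $\eta\in\mathbb R$. With $\Delta=\varepsilon^p$ for an arbitrary $p\ge1$, and $\eta_j=\eta_0+j\Delta$, we get
$$\mathbb P(Y^0\in I)=\frac1\Delta\int_0^\Delta\mathbb E\Big[\Delta\sum_{j\in\mathbb Z}\mathbf 1_I(Y^{\eta_j})\,\mathsf n_1(G+\eta_j)\Big]d\eta_0.$$
The bracket is always at most $2$.

Fix $\eta_0$. By (12), (13), Markov's inequality with high moments, and a union bound, w.o.p. $|G|\le L/2$ and
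$$|Y^{\eta_j}-G-\eta_j|\le\sqrt r,\qquad |Y^{\eta_{j+1}}-Y^{\eta_j}-\Delta|\le\sqrt r\,\Delta\qquad\text{whenever }|\eta_j|\le L.$$
On this event, the terms with $|\eta_j|>L$ contribute $O(\varepsilon^\infty)$. The other points $Y^{\eta_j}$ form an increasing grid that covers $[-L/3,L/3]$. Their contribution is $1+O(L\sqrt r)$ times a Riemann sum for $\mathbf 1_I\mathsf n_1$, a function of bounded variation. So the bracket equals
$$(1+O(L\sqrt r))\int_I\mathsf n_1+O(\varepsilon^p).$$
Finally, $\mathsf n_{\hat s}/\mathsf n_s=1+O(L^2e^{-\delta T})$ on $[-L,L]$, and both densities have mass $O(\varepsilon^\infty)$ outside. This proves (a).

*Step 3: identification of $Z$.* Write $\xi=\xi^0$, and let $t_r$ be the first time at which $|\xi_t|=r$. Until then, $X=\gamma+\xi$. All statements in this step and the next hold w.o.p.

By (5), $|\xi_t|\lesssim\varepsilon^\kappa$ for $t\le T$. So $t_r>T$. Apply the exponential martingale inequality to (10) on unit intervals, and use $|\psi(t)|\le Ce^{-\lambda t}$ and $\varepsilon L\le r^2$. This gives
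$$|Z-\psi(t)\cdot\xi_t|\le Cr^2e^{-\lambda t}\qquad(0\le t\le L^2). \tag{14}$$
By (a), $|Z|\ge e^{-\lambda L^2/2}$. Hence $t_r<L^2$, since otherwise $|Z|\le Cre^{-\lambda L^2}$.

By (5) and shadowing, there is a point $\hat x$ such that
$$|X_t-\varphi^t\hat x|\le C\varepsilon L$$
from time $0$ until the earlier of $L^2$ and the exit of $X$ from $O_z$. Let $x^s$ be the point of $W^s_{\rm loc}(z)$ nearest to $\hat x$. Then
$$|\hat x-x^s|\asymp|D(\hat x)|,\qquad \psi(0)\cdot(\hat x-x^s)=(1+o(1))D(\hat x).$$
Moreover, $|\varphi^tx^s-\gamma(t)|\le C|x^s-p_e|=o(r)$ for all $t\ge0$.

Up to time $t_r$, the difference $\varphi^t\hat x-\varphi^tx^s$ solves a linear equation with matrix $Db(\gamma(t))+O(r)$. Since $rL^2\to0$, (1) gives
$$\xi_t=e^{\lambda t}D(\hat x)\,(v_z+o(1))+o(r)\qquad(T\le t\le\min(t_r,L^2)). \tag{15}$$
At $t=t_r$ this shows that $e^{\lambda t_r}|D(\hat x)|\sim r$. Take the scalar product of (15) with $\psi(t_r)$ and use (14). We obtain
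$$Z=(1+o(1))\,D(\hat x). \tag{16}$$

The same argument without noise gives
$$m(x)=(1+o(1))\,D(\varphi^Tx)+O(e^{-\lambda L^2})\qquad\text{if }|x-\gamma(-T)|\le2\varepsilon^\kappa. \tag{17}$$
The last term covers the case where $r$ is not reached by time $L^2$. In that case both $m(x)$ and $D(\varphi^Tx)$ are $O(e^{-\lambda L^2})$, by (15).

*Step 4: proof of (b).* By (7) and (16), the orbit of $\hat x$ leaves $O_z$ along $e'$ by time $L^2/2+O(1)$. So does $X$. By Lemma 2, $V(X_t)\le\varepsilon^\kappa$ from time $0$ on.

While $|u|\ge e^{-2\lambda T}$, the point of $\Gamma$ nearest to $X_t$ therefore lies on $e'$ and moves continuously. It passes through $\gamma_{e'}(-T)$, where $|u|\asymp e^{-\lambda T}$. Hence $X$ hits $\Sigma_{e'}$. It cannot hit the other gate in $O_z$ first, because $u$ keeps its sign along the orbit of $\hat x$.

By (7), the hit occurs at shifted time $\tau-T=\lambda^{-1}\log(1/|Z|)-T+O(1)$. Between shifted times $T$ and $\tau-T$, both $X$ and $\gamma$ are within $o(1)$ of $z$. This proves (9).

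The hitting point is within $C\varepsilon L$ of $\varphi^{\tau-T}\hat x$. By the Lipschitz bound on $m_{e'}$ and by (17) for $e'$, the value of $m_{e'}$ there is
$$(1+o(1))\,D_{e'}(\varphi^\tau\hat x)+O(\varepsilon Le^{-\delta T}).$$
Here $\hat x\to p_e$ and $\varphi^\tau\hat x\to p_{e'}$. So (H2) and (16) give (8). ∎

For the starting point $x_0$, begin at time $t^\circ$ instead of $-T$. The same proof gives the proposition with $m=0$, with the integral (2) restricted to $[t^\circ,\infty)$, and with times shifted by $T+O(1)$. Everything below applies to this first step as well.

## 5. Proof of Theorem A

Let $\tau_0=0$ and $\tau_{j+1}=\inf\{t\ge\tau_j+T:X_t\in\Sigma\}$. We identify a path $w$ with the event $\{X_{\tau_j}\in\Sigma_{e_j},\ 1\le j\le n\}$. By (9), this agrees w.o.p. with the event that the itinerary begins with $w$.

Fix $w$ and write $\langle v\rangle=1+|v|$. For $x\in\Sigma_{e_j}$, write $m(x)=m_{e_j}(x)$ and put
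$$u_j(x)=\varepsilon^{-\sum_{i\ge j}(q_i-1)^+}\,\mathbb P_x(c_j,\dots,c_{n-1}),\qquad u_n=1.$$

**Lemma 4.** *For each $j<n$ the following hold.*

(i) *For every $p$, $\ u_j(x)\le C_p\langle m(x)/\varepsilon^{\min(1,q_j)}\rangle^{-p}$. If $m(x)\operatorname{sg}c_j\le0$, then $u_j(x)\le C_p\langle m(x)/\varepsilon\rangle^{-p}$.*

(ii) *Suppose $m(x_\varepsilon)/\varepsilon^{\alpha_j}\to v\in\mathbb R$ along a sequence $\varepsilon\to0$. If $\alpha_j<1$, suppose also that $v\operatorname{sg}c_j>0$. Then $u_j(x_\varepsilon)\to H_j(v)\in(0,\infty)$. The limit is unchanged if each step $c_i$ is required to last $(\zeta_i/\lambda_{z_i}\pm\delta)L$, for any fixed $\delta>0$.*

**Proof.** We use backward induction on $j$. Write $q=q_j$, $\rho=\rho_j$ and $s=s_{e_j}$, and assume $\operatorname{sg}c_j=+$. Let $E$ be the event in Proposition 3(b). Since $u_{j+1}$ is bounded, the strong Markov property gives
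$$u_j(x)=\varepsilon^{-(q-1)^+}\,\mathbb E_x\big[u_{j+1}(X_\tau);\ Z>0,\ E\big]+O(\varepsilon^\infty). \tag{18}$$

(i) On $E\cap\{Z>0\}$ we claim that, for every $p$,
$$u_{j+1}(X_\tau)\le C_p\langle Z/\varepsilon^q\rangle^{-p}. \tag{19}$$
If $j=n-1$, or if $Z^\rho\le\varepsilon$, then $Z/\varepsilon^q$ is bounded and the claim is clear. Otherwise (8) gives $m(X_\tau)\sim a_jZ^\rho$. If there is no switch at $j+1$, use the first bound in (i). If there is a switch, then $m(X_\tau)$ has sign opposite to $\operatorname{sg}c_{j+1}$, and we use the second. Both cases give $C_p\langle Z^\rho/\varepsilon^{\beta_{j+1}}\rangle^{-p}$ for all $p$, which is (19).

The function $\mathbf 1_{\{y>0\}}\langle y/\varepsilon^q\rangle^{-p}$ is a mixture of indicators of intervals. By Proposition 3(a), we may replace $Z$ by $\hat Z=m+\varepsilon sG$ in its expectation. Errors $O(\varepsilon^\infty)$ are absorbed by the asserted bounds, since $|m|\le1$.

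If $q\le1$, the first bound follows from $\langle m/\varepsilon^q\rangle\le\langle\hat Z/\varepsilon^q\rangle\langle sG\rangle$. The second follows from the Gaussian tail bound on $\mathbb P(\hat Z>0)$. If $q>1$, both follow from
$$\varepsilon^{1-q}\,\mathbb E\langle\hat Z/\varepsilon^q\rangle^{-p-2}=\int\mathsf n_s(\varepsilon^{q-1}y-m/\varepsilon)\,\langle y\rangle^{-p-2}dy\le C_p\langle m/\varepsilon\rangle^{-p}.$$
Here we used $\langle m/\varepsilon\rangle\le\langle y\rangle\langle\varepsilon^{q-1}y-m/\varepsilon\rangle$.

(ii) Since $\rho_i\zeta_i\ge\beta_{i+1}$, we have $\alpha_i\ge\beta_i$ for every $i$. So if $\alpha_i<1$, there is no switch at $i$, and $q_i\le\alpha_i=\zeta_i$.

Suppose $Z/\varepsilon^{\zeta_j}\to y>0$ along a sequence of outcomes in $E$. By (8) and (9),
$$m(X_\tau)/\varepsilon^{\alpha_{j+1}}\to A_j(y),\qquad\tau/L\to\zeta_j/\lambda_{z_j}.$$
If $j+1<n$ and $\alpha_{j+1}<1$, there is no switch at $j+1$, so $A_j(y)$ has the sign required in (ii). By induction,
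$$u_{j+1}(X_\tau)\to H_{j+1}(A_j(y)). \tag{20}$$

If $\alpha_j<1$, then $Z/\varepsilon^{\zeta_j}\to v$ in probability and the prefactor in (18) equals $1$. Bounded convergence proves the claim.

If $\alpha_j=1$, then $(q-1)^+=\zeta_j-1$. By Proposition 3(a), on each compact interval $J\subset(0,\infty)$,
$$\varepsilon^{1-\zeta_j}\,\mathbb P(Z/\varepsilon^{\zeta_j}\in dy)\ \Longrightarrow\ \mathsf n_s\big(y\mathbf 1_{\{\zeta_j=1\}}-v\big)\,dy.$$
Condition on $E\cap\{Z/\varepsilon^{\zeta_j}\in J\}$. Skorokhod representation, (20) and bounded convergence show that this part of (18) tends to the part over $J$ of the integral defining $H_j(v)$.

The remaining part of (18) vanishes as $\varepsilon\to0$ and then $J\uparrow(0,\infty)$. For $\zeta_j=1$ this follows from the boundedness of $u_{j+1}$. For $\zeta_j>1$, (19) bounds it by $C\int_{(0,\infty)\setminus J}\langle y\rangle^{-2}dy+o(1)$.

The limit is positive by induction and finite by (i). The restrictions on durations do not affect (20), so the same proof applies to them. ∎

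Taking $j=0$ and $m=0$ proves Theorem A under (H3).

So far, (H3) has been used only to keep the exponent $\kappa$ fixed. Without it, use at step $j$ the ball of radius $\varepsilon^{\kappa_j}$ about $\gamma_{e_j}(-T)$ as the gate, with $\kappa_0=\frac12$. Step $j$ lasts at least $\delta\kappa_jL$. By (6) and shadowing, it ends within $\varepsilon^{\kappa_{j+1}}$ of the outgoing edge, for some $\kappa_{j+1}\in(0,\kappa_j]$. This replaces Lemma 2 in Step 4, and the rest of the proof is unchanged. ∎

## 6. Renewal structure

Put $R_f=\{x\in\Sigma_{e_f}:|m(x)|\le\varepsilon/L\}$. By Lemma 4(ii), for each path $w$ starting with $e_f$,
$$\mathbb P_x(w)\sim h(w)\,\varepsilon^{\theta(w)}\qquad\text{uniformly in }x\in R_f. \tag{21}$$
Thus in $R_f$ the process has forgotten its past, even as far as rare events are concerned.

**Lemma 5.** *Choose $N$ so that $\kappa\prod_{c\in f}\rho_c^N>1$ for every cycle $f$.*

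(a) *W.o.p., if the process follows the block $f^N$, it ends in $R_f$.*

(b) *There is $n_0$ such that, from any $x\in\Sigma$, the first $n_0$ steps contain a block with probability at least $3^{-n_0}$.*

**Proof.** (a) W.o.p., $|Z|\le|m|+\varepsilon L$. Suppose $|m|\le\varepsilon^{\alpha-o(1)}+C\varepsilon/L^2$. By (8), one step gives the same bound with $\alpha$ replaced by $\rho_c\min(\alpha,1)$. Start from $\alpha=\kappa$. After the block, the exponent is the minimum of $\kappa\prod\rho_c^N$ and the products of $\rho$ over the terminal segments of $f^N$. By (3), all of these exceed $1$.

(b) After a corner $c$, w.o.p. the new value of $m$ either has the sign of $a_c$ or is $O(\varepsilon/L^2)$. By Proposition 3(a), the next corner is then $Sc$ with probability at least $\frac12-o(1)$. Every sufficiently long path without switches contains a block. ∎

**Lemma 6.** *Let $\mathcal W$ be a nonempty set of initial segments of excursions from $f$, none extending another. Then $\theta=\min_{w\in\mathcal W}\theta(w)$ is attained. Uniformly in $n$ and $x\in\Sigma_{e_f}$,*
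$$\sum_{w\in\mathcal W,\ |w|=n}\mathbb P_x(w)\le Ce^{-\delta n}\varepsilon^\theta. \tag{22}$$
*Consequently, uniformly in $x\in R_f$,*
$$\mathbb P_x(\mathcal W)\sim\varepsilon^\theta\sum_{w\in\mathcal W,\ \theta(w)=\theta}h(w),$$
*and the series converges.*

**Proof.** At a switch, $\beta=1$. So the numbers $q_i$ between two consecutive switches depend only on that stretch of the path. If there is no switch after $i$, then $q_i=0$. If the first switch after $i$ is at $j$, then
$$q_i\le(\rho_i\cdots\rho_{j-1})^{-1}.$$
By (H3), this is less than $1$ once $j-i$ exceeds a constant $n_1$.

It follows that $\theta(w)$ is a sum of costs of subpaths with at most $n_1+1$ corners, each ending at a switch. Two consecutive subpaths can overlap only in one switching corner, and their costs add when they are merged. These costs take finitely many values, so the minimum $\theta$ is attained.

Let $\theta_*$ be the least positive such value, and put $k=\lceil\theta/\theta_*\rceil$, with $k=0$ if $\theta=0$. Each $w\in\mathcal W$ contains at most $k$ disjoint subpaths, of total length at most $k(n_1+1)$, whose costs sum to at least $\theta$. When $|w|=n$, there are at most $Cn^k$ choices for these subpaths and their positions.

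Fix one choice and apply the strong Markov property from left to right. By Lemma 4(i), the chosen subpaths contribute a factor $C\varepsilon^\theta$. No block is completed before the last step. So by Lemma 5(b), the gaps contribute a factor $(1-3^{-n_0})^{n/n_0-C}$. Summing over the choices proves (22). The last assertion follows from (21) by dominated convergence. ∎

Call an excursion of the process *regular* if it has at most $L^2$ steps, each step lasts at most $L^2$ and tracks its edge as in (9), and it ends in $R_g$, where $g^N$ is its final block. By Proposition 3 and Lemma 5, an excursion is regular w.o.p.

Each excursion lasts at least $T$. So conditioning each successive excursion to be regular changes the law of $X$ on any polynomial time interval by $O(\varepsilon^\infty)$ in total variation. We make this conditioning from now on.

**Proposition 7.** *For an excursion from $f$, uniformly in its starting point $x\in R_f$,*
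$$\mathbb P_x(\text{it goes to }g)\sim h_{fg}\,\varepsilon^{\theta_{fg}},$$
$$\mathbb E_x[\text{time in }B_z]\sim\ell_f(z)\,\varepsilon^{\theta_f(z)}L,\qquad \mathbb E_x[\text{duration}]\sim\ell_fL.$$
*When an exponent is infinite, the corresponding quantity is zero.*

**Proof.** The first formula is Lemma 6.

For the second, we use (9). Only excursions passing $z$ spend time in $B_z$, and that time is
$$\sum_{j:\,z_j=z}(\tau_{j+1}-\tau_j)+O(|w|T).$$
The one exception is an initial time $O(T)$ near the tail of $e_f$. This is harmless: the excursion $f^N$ passes that saddle at cost zero, and $T=o(L)$.

By Proposition 3, a step at a saddle $z'$ lasts longer than $AL$ with probability $O(\varepsilon^{A\lambda_{z'}-1})$. A regular excursion lasts at most $L^4$. So for large fixed $A$, excursions containing such a step contribute $o(\varepsilon^{\theta_f(z)})$ to the expectation. On the other excursions, the time is at most $A|w|L$. Now apply dominated convergence, using Lemma 4(ii) for each $w$ and (22) for the sum.

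The third formula is proved in the same way. ∎

The arrows with $\theta_{fg}<\infty$ form a strongly connected graph on $\mathcal F$. To see this, follow any path from $e_f$ to $e_g$, continue with $g^N$, and cut the result into excursions. Similarly, each saddle is passed by some excursion.

## 7. Proofs of Theorems B, C and D

We use the following comparison result.

**Lemma 8** (Freidlin–Wentzell [7, Ch. 6, Lemma 3.3]). *Let the state space of a Markov chain be partitioned into finitely many classes $\mathcal X_i$, some of them absorbing. Suppose that*
$$a^{-1}p_{ij}\le P(x,\mathcal X_j)\le a\,p_{ij}$$
*for every nonabsorbing $i$, every $x\in\mathcal X_i$ and every $j\ne i$. Give each forest whose roots are exactly the absorbing classes the weight $\prod_{i\to j}p_{ij}$, and assume that the total weight is positive. Then the probability of absorption in $\mathcal X_j$ from $x\in\mathcal X_i$ is within a factor $a^C$ of the fraction of the weight carried by forests in which $i$ leads to $j$. Here $C$ depends only on the number of classes.*

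**Proof of Theorem B.** Put $t_\varepsilon=t\,\varepsilon^{-\chi}L$. Observe $X$ at the ends of its excursions, as a chain on disjoint copies of the sets $R_f$. Send it to an absorbing state $\dagger_f$ if the clock $\mathbf e_1$ rings during an excursion from $f$.

Excursions last at most $L^4=o(t_\varepsilon)$. By Proposition 7, the transition probabilities from $R_f$ are uniformly asymptotic to $h_{fg}\varepsilon^{\theta_{fg}}$ for $R_g$, and to $\ell_f\varepsilon^\chi/t$ for $\dagger_f$. Given absorption at $\dagger_g$, the probability that $X_{\mathbf e_1}\in B_z$ is asymptotic to $\ell_g(z)\varepsilon^{\theta_g(z)}/\ell_g$. Lemma 8 therefore gives, uniformly in $x\in R_f$,
$$\mathbb P_x(X_{\mathbf e_1}\in B_z)=(1+o(1))\sum_g\Pi_\varepsilon(f,g)\,\frac{\ell_g(z)\,\varepsilon^{\theta_g(z)}}{\ell_g}+O(\varepsilon^\infty). \tag{23}$$
The balls $B_z$ can be arbitrarily small. So, given absorption at $\dagger_g$, the law of $X_{\mathbf e_1}$ tends to $\nu_g$.

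From $x_0$, the first block is completed by time $L^4$ w.o.p. By the proof of Lemma 6, the law of its cycle converges to some $\pi$. This proves the limit formula for $k=1$.

To iterate, consider the graph of arrows of cost zero. If $\Pi(f,g)>0$, the expected number of visits to $g$ before the clock rings is of order $\varepsilon^{-\chi}$. The expected number of jumps of positive cost is $o(\varepsilon^{-\chi})$. Between such jumps, the transient states of the zero-cost graph receive $O(1)$ visits on average. So $g$ lies in a closed communicating class of that graph.

With probability $1-o(1)$, the interrupted excursion has cost zero and ends before $\mathbf e_2$, at some $g'$ in that class. From $g'$, the chain reaches $g$ before the next ring with probability $1-o(1)$. Hence $\Pi(g',\cdot)=\Pi(g,\cdot)$. The strong Markov property at the end of the interrupted excursion now gives the formula for every $k$.

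Finally, the total weight of the forests with $n$ roots is of order $\varepsilon^{V_n+n\chi}$. Between breakpoints a single value of $n$ dominates, and the factor $(\varepsilon^\chi/t)^n$ cancels. ∎

**Lemma 9.** *From any $x\in U$, w.o.p. the process enters $\bigcup_fR_f$ by time $\varepsilon^{-3}$.*

**Proof.** By Lemma 2, w.o.p. $V(X_t)\le\varepsilon^\kappa$ for $CL\le t\le\varepsilon^{-3}$. If at time $CL$ the process is within $\varepsilon^\kappa$ of $\gamma_e([-2T,0])$ for some $e$, then by (5) it follows that edge to within $\varepsilon^{\kappa-o(1)}$ of $p_e$. So in every case, within a further time $2T$, it lies well inside some $O_z$ with $|u|\le Ce^{-2\lambda_zT}$. As in Step 4 of Proposition 3, w.o.p. it cannot leave $O_z$ from there without hitting a gate.

For small $r_0$, the generator applied to $u^2$ is at least $\varepsilon^2(|\sigma^\top\nabla u|^2-C|u|)\ge\delta\varepsilon^2$ on $O_z$. So the mean exit time from $O_z$ is at most $C\varepsilon^{-2}$ from every point. By the Markov property, w.o.p. the exit occurs within time $\varepsilon^{-3}/2$. Lemma 5 finishes the proof. ∎

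**Proof of Theorem C.** Take $t=1$ and $\chi$ large, and write $\mathbf e=\mathbf e_1$. Forests with one root then dominate both the numerator and the denominator of $\Pi_\varepsilon$, so
$$\Pi_\varepsilon(f,g)\sim\frac{\mathsf T_g\,\ell_g}{\sum_{g'}\mathsf T_{g'}\,\ell_{g'}}.$$
Let $M_z$ be the middle expression in (4). It is a ratio of nonzero finite sums of positive monomials, so $M_z\sim C_z\varepsilon^{\Theta_z}$. Also $\sum_zM_z\to1$. By Lemma 9, (23) and Lemma 2, uniformly in $x\in U$,
$$\mathbb P_x(X_{\mathbf e}\in B_z)=(1+o(1))M_z+O(\varepsilon^{\chi-3}),\qquad \mathbb P_x(X_{\mathbf e}\notin U)=O(\varepsilon^{\chi-3}). \tag{24}$$

Under $\mathbb P_{\mu_\varepsilon}$, both $X_0$ and $X_{\mathbf e}$ have law $\mu_\varepsilon$. Therefore
$$\mathbb P_{\mu_\varepsilon}(X_0\notin U,\ X_{\mathbf e}\in U)=\mathbb P_{\mu_\varepsilon}(X_0\in U,\ X_{\mathbf e}\notin U)=O(\varepsilon^{\chi-3})\,\mu_\varepsilon(U).$$
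Splitting according to whether $X_0\in U$, we get
$$\mu_\varepsilon(B_z)=\big[(1+o(1))M_z+O(\varepsilon^{\chi-3})\big]\,\mu_\varepsilon(U).$$
Taking $\chi>3+\max_z\Theta_z$ proves (4). Weak convergence follows because the balls are arbitrarily small and $\sum_zM_z\to1$.

For a cellular flow, take $U$ to be the complement of small neighbourhoods of the sources. Near a source, the generator applied to an adapted squared norm is at least $\delta\varepsilon^2$. So from every point, w.o.p. the process reaches $U$ by time $\varepsilon^{-3}$. Then (24) holds on the whole torus, and $\mu_\varepsilon(U)\to1$. ∎

**Proof of Theorem D.** Call an edge an *exit edge* if it meets $\partial\Omega$. W.o.p., the process leaves $\Omega$ within time $T+O(1)$ of first reaching the gate of an exit edge, and not earlier. It exits near the first intersection of that edge with $\partial\Omega$.

Stop each excursion if it reaches an exit edge. Lemma 6 and the proof of Proposition 7 apply to the stopped excursions. Thus each outcome has probability zero or asymptotic to a positive monomial in $\varepsilon$. Each mean duration is asymptotic to a positive multiple of $L$.

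Take an independent exponential time $\mathbf e$ of mean $t_\varepsilon=\varepsilon^{-\chi}L$, and apply Lemma 8. The nonabsorbing classes are the starting point and the sets $R_f$ with $e_f\subset\Omega$. The absorbing classes are the exit edges and a state $\dagger$ for the clock. By strong connectivity, an exit edge is accessible from every nonabsorbing class.

For large $\chi$, the total weight is therefore dominated by forests with no arrow to $\dagger$. So the probability of each exit edge converges. Among forests in which the starting point leads to $\dagger$, those with exactly one arrow to $\dagger$ dominate. Hence
$$\mathbb P_{x_0}(\mathbf e<\tau_\Omega)\sim C\varepsilon^{\chi-\Theta},$$
where $C$ and $\Theta$ do not depend on the large number $\chi$.

The same argument from each $R_f$, together with Lemma 9, shows that $\sup_{x\in\Omega}\mathbb P_x(\tau_\Omega>\varepsilon^{-K})\le\frac12$ for some $K$. This bound holds for the original, unconditioned process too. By the Markov property, $\mathbb E_{x_0}\tau_\Omega^2\le C\varepsilon^{-2K}$. Finally,
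$$t_\varepsilon\,\mathbb P_{x_0}(\mathbf e<\tau_\Omega)=\mathbb E_{x_0}\tau_\Omega+O\big(\mathbb E_{x_0}\tau_\Omega^2/t_\varepsilon\big).$$
Taking $\chi$ large gives $\mathbb E_{x_0}\tau_\Omega\sim C\varepsilon^{-\Theta}L$. The first step alone takes time of order $L$, so $\Theta\ge0$. ∎
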